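\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Roman{assumption}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\overline G}
\newcommand{\bGe}{\overline G_e}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\sN}{\sqrt N}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\DeclareMathOperator{\osc}{osc}

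\title{The Halfin--Whitt limit of a join-the-shortest-queue network\\
with general service times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Join-the-shortest-queue is the standard benchmark for load balancing in large
server systems. We consider $N$ parallel first-come first-served queues under this
rule, with arrival rate $N-\beta\sqrt N$. The diffusion limit of this network is
known for exponential service times, and Eschenfeldt and Gamarnik asked what
happens for general ones. We describe the network by the survival profiles of the
jobs in service at queues of each length. For every service distribution with
finite mean, we show that the scaled numbers of idle servers and waiting jobs
converge to the solution of a reflected Volterra equation driven by a Gaussian
process. When arrivals are Poisson, and the service distribution has finite
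variance and a density of bounded variation, we show that this equation has a
unique stationary law and that the stationary networks converge to it. In
particular, the steady-state probability of waiting longer than $y$ is
$N^{-1/2}(\kappa\bGe(y)+o(1))$, where $\kappa>0$ and $\bGe$ is the tail of the
equilibrium residual service time.
\end{abstract}

\section{Introduction}

\subsection{Background and Discussion of Results}

In a large server farm, jobs are usually assigned to servers on arrival, and the
aim is to combine high utilization with very little waiting. The benchmark for
this task is the join-the-shortest-queue (JSQ) rule. Its behavior near critical
load is understood in detail when service times are exponential. The goal of this
article is to determine that behavior for general service distributions, both on
finite time intervals and in steady state.

The model has $N$ identical servers, each with its own infinite buffer. An
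arriving job joins a queue with the fewest jobs, counting the one in service, and
ties are broken uniformly at random. Servers work in first-come first-served
order. Service times are i.i.d.\ with distribution function $G$ and mean one. The
arrival rate is
\[
  \lambda=\lambda_N=N-\beta\sN ,\qquad \beta>0 \text{ fixed},
\]
which is the regime of Halfin and Whitt \cite{HW}.

For Poisson arrivals and exponential service, Eschenfeldt and Gamarnik \cite{EG}
proved that the numbers of idle servers and of waiting jobs, divided by $\sN$,
converge to a two-dimensional reflected diffusion. Other routing rules have the
same limit \cite{MBLW}. Braverman proved convergence of the stationary
distributions \cite{Br20} and found its rate \cite{Br23}, and Banerjee and
Mukherjee \cite{BM} studied the tails of the limit. See \cite{Survey} for a survey
and \cite{You} for recent work on stationary limits under other routing rules. The
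extension to general service times was posed as an open problem in \cite{EG}.

To our knowledge, the many-server results available for non-exponential service
concern lighter loads. For the related join-the-idle-queue rule at a fixed load,
the probability of waiting vanishes if $G$ has a decreasing hazard rate
\cite{Sto}, or if the load is below $1/2$ \cite{FS}. The closest results are those
of Liu, Gong and Ying \cite{LGY1,LGY2}. They prove that waiting vanishes under JSQ
for Coxian service times, finite buffers and loads $1-N^{-\alpha}$ with
$\alpha<1/2$. The Halfin--Whitt regime is the case $\alpha=1/2$. In that regime,
general service times have been treated for the GI/GI/$N$ queue, which has one
central buffer \cite{Reed,KR,GG,AR19b,AR20}. There a server never idles while a
job waits. Under JSQ, order $\sN$ servers idle while order $\sN$ jobs wait, so the
tightness arguments for a central buffer do not apply. Nor does the generator
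method of \cite{Br20}, because the queue lengths are no longer Markov.

Our starting point is an idea that Aghajani and Ramanan \cite{AR19a} introduced to
obtain the hydrodynamic limit of the power-of-$d$ rule with $d$ fixed. For each
$\ell$, they record the ages of the jobs in service at queues of length at least
$\ell$. They test these measures against conditional survival probabilities, and
use mass balance to obtain a renewal equation for the unknown flow into service.
We apply this scheme to JSQ on the scale $\sN$. Only $\ell=1$ and $\ell=2$ remain
in the limit, and they give a pair of convolution equations with a reflection term
(Definition \ref{def_limit}). Theorem \ref{thm_transient} proves convergence to
these equations for renewal arrivals and every service distribution with finite
mean. Theorem \ref{thm_stationary}, our main result, proves convergence in steady
state.

The steady-state theorem needs three further ingredients. First, we prove a
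maximum principle for the increments of the number of waiting jobs. Together with
the renewal equation, it bounds all moments of the number of idle servers
(Proposition \ref{prop_idle}). Second, we show that many waiting jobs force the
idle pool to empty very frequently, which gives the queue a negative drift
(Propositions \ref{prop_collapse} and \ref{prop_queue}). The general plan of
combining drift with state space collapse is that of \cite{ES}. Here the Lyapunov
function has to depend on the past, since a job can wait behind a very long
service. Third, we prove uniqueness of the stationary limit by a change of measure
on the noise, in the spirit of the asymptotic couplings in \cite{HMS,AR19b}. We
also compare the network with an infinite-server queue, as Reed \cite{Reed} did
for the GI/GI/$N$ queue.

The results give the asymptotics of delay (Corollary \ref{cor_delay}). A fraction
of about $\kappa/\sN$ of the jobs wait, and those that do wait for an equilibrium
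residual service time. The constant $\kappa$ is determined by the limit equations;
we have no closed formula for it. The steady-state theorem covers uniform,
lognormal and finite-variance Pareto service times, among others. It does not
cover non-Poisson arrivals or service distributions with atoms, for which we prove
only the finite-horizon theorem.

Section \ref{sec_main} states the assumptions and results. Section
\ref{sec_limit} analyzes the limit equations. Section \ref{sec_dyn} describes the
dynamics of the $N$-server network, and Section \ref{sec_est} proves the
steady-state estimates. The convergence results are proved in Section
\ref{sec_conv}, and three auxiliary lemmas in the appendices.

\subsection{Common Notation}

We write $\bG=1-G$, $G_e(t)=\int_0^t\bG(y)\,dy$ and $\bGe=1-G_e$, and $v$ denotes
a generic service time. For a function $f$, let $f(s,t]=f(t)-f(s)$,
$\|f\|_{[0,t]}=\sup_{[0,t]}|f|$ and $\osc_Jf=\sup_{s,t\in J}|f(t)-f(s)|$. Kernels
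vanish on $(-\infty,0)$, and $*$ is ordinary convolution. If $X$ has locally
finite variation, we set
\[
  k\star X(t)=\int k(t-s)\,dX(s).
\]
The integral is over $(0,t]$ when the time set is $[0,\infty)$, and over
$(-\infty,t]$ when it is $\R$. If $k$ is absolutely continuous on $[0,\infty)$
with $k(0)=1$, then
\begin{equation}\label{diff}
  d(k\star X)=dX+(k'\star X)\,dt .
\end{equation}
The space $H^1$ consists of the absolutely continuous $\phi$ on $[0,\infty)$ with
$\phi,\phi'\in L^2$.

The symbol $\Rightarrow$ denotes weak convergence in the Skorokhod topology. A
sequence is $C$-tight if it is tight and all its limits are continuous. A hat
denotes division by $\sN$. Constants $c,C,C_p$ may depend on $\beta$ and $G$, but
not on $N$. For a random variable $X$ with $L^p$ norm $\|X\|_p$, we write
$X=\cO(a)$ if $\|X\|_p\le C_pa$ for \emph{every} $p<\infty$, uniformly in the
parameters present. The inequality $X\le X'+\cO(a)$ means $(X-X')^+=\cO(a)$. An
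event is \emph{negligible} if its probability is $O(N^{-k})$ for every $k$.

\section{Main Results}\label{sec_main}

\subsection{Basic Assumptions}

Let $A$ be the arrival process. Job $j$ arrives at time $\gamma_j$, enters service
at time $\alpha_j$ and has service time $v_j$. Arrivals, service times and
tie-breaking variables are independent. We suppress the dependence on $N$.

\begin{assumption}\label{asm_basic}
We have $A(t)=A^\circ(\lambda t)$, where $A^\circ$ is a renewal process whose
interarrival distribution is continuous, with mean one and variance
$c_a^2<\infty$. The service distribution has mean one and $G(0)=0$.
\end{assumption}

For $t\ge0$ let
\[
  Z_+(t)=\#\{j:0<\gamma_j\le t<\gamma_j+v_j\}-\lambda G_e(t).
\]
This is the centered content of an infinite-server queue that starts empty. By the
functional central limit theorem for such queues \cite{Bor,KP},
$\hat Z_+\Rightarrow\cZ_+$, where $\cZ_+$ is a continuous centered Gaussian process
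with
\begin{equation}\label{cov}
  \E[\cZ_+(s)\cZ_+(t)]=\int_0^s\bG(t-u)\bigl(1+(c_a^2-1)\bG(s-u)\bigr)du,
  \qquad 0\le s\le t.
\end{equation}

For the steady-state results we add the following.

\begin{assumption}\label{asm_stat}
Arrivals are Poisson, $\E v^2<\infty$, and $G$ has a density $g$ of bounded
variation on $[0,\infty)$.
\end{assumption}

With Poisson arrivals and $\lambda<N$, the network is positive Harris recurrent
\cite{FC,Bra}. It therefore has a unique stationary version, which we define for
all $t\in\R$.

\subsection{State Representation}

For $\ell\ge1$ and $s\le t$, let $F_\ell(s,t)$ be the number of servers that hold
at least $\ell$ jobs at time $s$ and whose service in progress at time $s$ ends
after time $t$. We call $F_\ell(s,\cdot)$ the \emph{survival profile} at level
$\ell$. Its conditional mean, given the queue lengths and ages at time $s$, is the
integral of $\bG(\cdot+t-s)/\bG(\cdot)$ against the age measure $\nu_\ell(s)$ of
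\cite{AR19a}.

Let $I(t)=N-F_1(t,t)$ be the number of idle servers, and let $S(t)=F_2(t,t)$ be the
number of servers with a waiting job. Let $Q(t)$ be the number of waiting jobs, so
that $Y=Q-S$ counts the jobs in position three or higher. An arrival is
\emph{delayed} if it finds no idle server. A \emph{release} is the entry into
service of a job that has waited. Let $U$, $R$ and $K$ count delayed arrivals,
releases and all service entries, respectively, with value $0$ at time $0$. Then
\begin{equation}\label{balance}
  dQ=dU-dR=dA-dK,\qquad \int I\,dU=0 .
\end{equation}
Moreover, $Y$ increases only at times when $S=N$.

\subsection{Limit Equations}

\begin{definition}[Limit equations]\label{def_limit}
Let $\xi_1,\xi_2,z$ be continuous on $[0,\infty)$, with $\xi_1(0)\le0$, $\xi_2$
nonincreasing and $z(0)=0$. Continuous functions $(\cI,\cQ,\cU)$ solve the
\emph{limit equations} with data $(\xi_1,\xi_2,z)$ if
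\begin{gather}
  \cQ=\xi_2+\bGe\star\cU,\qquad
  \cI=-\xi_1+\beta G_e-z+\bG\star\cQ, \label{lim}\\
  \cI\ge0,\qquad \cU\text{ is nondecreasing},\qquad \cU(0)=0,\qquad
  \int\cI\,d\cU=0. \label{refl}
\end{gather}
\end{definition}

To define the stationary version, let $\mathbb B$ be Gaussian white noise on
$\R\times(0,\infty)$ with intensity $ds\,G(dy)$, and take continuous versions of
\begin{equation}\label{noise}
  \cZ_\pm(t)=\mathbb B\bigl(\{(s,y):\ \pm s>0,\ s\le t<s+y\}\bigr),\qquad t\in\R .
\end{equation}
Then $\cZ_+$ vanishes for $t\le0$ and satisfies \eqref{cov} with $c_a=1$. The sum
$\cZ=\cZ_-+\cZ_+$ is stationary, with covariance $\bGe(|t-s|)$.

\begin{definition}[Stationary solution]\label{def_stat}
A continuous process $(\cI,\cQ,\cU)$ on $\R$, defined together with a pair
$(\cZ_-,\cZ_+)$ having the law \eqref{noise}, is a \emph{stationary solution} if it
satisfies \eqref{refl} and
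\begin{equation}\label{limstat}
  \cQ=\bGe\star\cU,\qquad \cI=\beta-\cZ+\bG\star\cQ ,
\end{equation}
the law of $(\cI,\cQ,d\cU)$ is shift invariant, $\E[\cU(1)^2]<\infty$, and $\cZ_+$
is independent of the pair $(\cZ_-,\cU|_{(-\infty,0]})$.
\end{definition}

\begin{remark}
If $G$ is exponential, then $\cZ$ is an Ornstein--Uhlenbeck process and
\eqref{limstat} becomes $d\cI=(\beta-\cI-\cQ)dt+\sqrt2\,dB+d\cU$ and
$d\cQ=-\cQ\,dt+d\cU$, with $B$ a Brownian motion. This is the diffusion of
\cite{EG}.
\end{remark}

The following theorem is proved in Section \ref{sec_limit}.

\begin{theorem}\label{thm_unique}
Under Assumption \ref{asm_basic}, the limit equations have exactly one solution
for each choice of data. If Assumption \ref{asm_stat} also holds, then all
stationary solutions $(\cI,\cQ,\cU)$ have the same law.
\end{theorem}

The form of \eqref{limstat} has a simple explanation. Almost all servers hold
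exactly one job, so a delayed arrival picks a nearly uniform server. The residual
service time at that server has distribution close to $G_e$. A job delayed at time
$s$ is therefore still waiting at time $t$ with probability about $\bGe(t-s)$,
which gives the first equation. If no job ever waited, the scaled number of idle
servers would be $\beta-\cZ$, as in an infinite-server queue. An increase $d\cQ(s)$
of the queue removes that many service entries at time $s$, and a fraction
$\bG(t-s)$ of them would still occupy a server at time $t$. This gives the second
equation.

\subsection{Convergence Results}

For the finite-horizon result we need a condition on the initial state.

\begin{assumption}\label{asm_init}
At time $0$ no queue holds more than two jobs. The initial queue lengths and
residual service times are independent of the arrivals, the tie-breaking variables
and the service times of all jobs not yet in service. For some continuous
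processes $\xi_1,\xi_2$,
\[
  (\xi_1^N,\xi_2^N):=N^{-1/2}\bigl(F_1(0,\cdot)-N\bGe,\ F_2(0,\cdot)\bigr)
  \Rightarrow(\xi_1,\xi_2).
\]
\end{assumption}

The convergence holds, for example, if $\hat I(0)$ and $\hat Q(0)$ converge to
constants and, given the queue lengths, the residual service times are i.i.d.\
with distribution $G_e$.

\begin{theorem}\label{thm_transient}
Under Assumptions \ref{asm_basic} and \ref{asm_init},
$(\hat I,\hat Q,\hat U)\Rightarrow(\cI,\cQ,\cU)$, where the limit solves the limit
equations with data $(\xi_1,\xi_2,\cZ_+)$, and $\cZ_+$ is independent of
$(\xi_1,\xi_2)$.
\end{theorem}

\begin{theorem}\label{thm_stationary}
Under Assumptions \ref{asm_basic} and \ref{asm_stat}, a stationary solution
$(\cI,\cQ,\cU)$ exists, and the stationary networks satisfy
$(\hat I,\hat Q,\hat U)\Rightarrow(\cI,\cQ,\cU)$. All moments of $\hat I(0)$ and
$\hat S(0)$ converge to those of $\cI(0)$ and $\cQ(0)$. The steady-state
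probability that some queue holds three or more jobs is $O(N^{-k})$ for every $k$.
\end{theorem}

\begin{corollary}\label{cor_delay}
In the setting of Theorem \ref{thm_stationary}, let $W$ be the steady-state waiting
time, and let $\kappa=\E[\cU(1)]$. Then $0<\kappa<\infty$ and
\[
  \lim_{N\to\infty}\sN\,\PP\{W>y\}=\kappa\,\bGe(y),\qquad y\ge0.
\]
If $\E v^{2+\varepsilon}<\infty$ for some $\varepsilon>0$, then also
$\sN\,\E W\to\kappa\,\E v^2/2$.
\end{corollary}

\section{Analysis of the Limit Equations}\label{sec_limit}

\subsection{A Reflection Map with Memory}

Let $h=\bG-\bG*\bG$. This function is right continuous, has bounded variation and
satisfies $h(0)=1$. By \eqref{diff},
\begin{equation}\label{hker}
  \bG\star(\bGe\star u)=h\star u .
\end{equation}

\begin{lemma}\label{lem_map}
For every c\`adl\`ag $f$ on $[0,\infty)$ with $f(0)\ge0$, there is a unique
c\`adl\`ag pair $\Gamma(f)=(i,u)$ that satisfies \eqref{refl} and
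$i=f+h\star u$. It is continuous if $f$ is, and
$\|\Gamma(f)-\Gamma(\tilde f)\|_{[0,t]}\le C_T\|f-\tilde f\|_{[0,t]}$ for $t\le T$.
\end{lemma}

\begin{proof}
We have $h\star u(t)=u(t)+\int_{(0,t]}u(t-y)\,dh(y)$. By Skorokhod's formula, the
problem is equivalent to
\[
  u(t)=\sup_{s\le t}\Bigl(-f(s)-\int_{(0,s]}u(s-y)\,dh(y)\Bigr)^+ .
\]
Choose $c$ with $\int_{(0,\infty)}e^{-cy}|dh|(y)\le1/2$. In the norm
$\sup_{s\le t}e^{-cs}|\cdot|$, the right side is $1/2$-Lipschitz in $u$ and
$1$-Lipschitz in $f$. If $f$ is continuous, it maps the continuous functions that
vanish at $0$ into themselves. The contraction principle gives all the claims.
\end{proof}

The next lemma solves the renewal equation with bounds that hold on the whole
half-line.

\begin{lemma}\label{lem_inverse}
Under Assumption \ref{asm_stat} the following hold.
\begin{enumerate}
\item[(a)] There is a finite signed measure $\sigma$ on $[0,\infty)$ with
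$g=\sigma*\bG$ a.e.
\item[(b)] Every $\phi\in H^1$ with $\phi(0)=0$ equals $\bG*b$ for some
$b\in L^2(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal L$ denote the Laplace transform. The Paley--Wiener theorem
\cite[Theorem 2.4.1]{GLS} states that if $k\in L^1(0,\infty)$ and $1+\mathcal Lk$
has no zero in $\{\operatorname{Re}z\ge0\}$, then $1/(1+\mathcal Lk)=\mathcal L\mu$
for a finite signed measure $\mu$ on $[0,\infty)$. Take $k=\bG-g$. Then
$1+\mathcal Lk(z)=(1+z)\mathcal L\bG(z)$. This has no zero, since
$\mathcal L\bG(0)=1$, while for $z\ne0$ we have
$\mathcal L\bG(z)=(1-\mathcal Lg(z))/z$ and $|\mathcal Lg(z)|<1$. Hence
$\mu*\bG(t)=e^{-t}$. Now take $\sigma=\mu*(g\,dt+dg)$, where $dg$ includes the jump
at $0$, and $b=\mu*(\phi+\phi')$.
\end{proof}

\subsection{Proof of Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm_unique}]
By \eqref{hker}, the limit equations say that $\cQ=\xi_2+\bGe\star\cU$ and
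\begin{equation}\label{reduce}
  (\cI,\cU)=\Gamma\bigl(-\xi_1+\beta G_e-z+\bG\star\xi_2\bigr).
\end{equation}
This proves the first claim.

Now consider a stationary solution. Then $\cI=\beta-\cZ+h\star\cU$ on $\R$. Hence
$(\cI,\cU)=\Gamma(\xi-\cZ_+)$ on $[0,\infty)$, where
\[
  \xi=\beta-\cZ_-+\phi,\qquad \phi(t)=\int_{-\infty}^0h(t-s)\,d\cU(s).
\]
We call $(\cZ_-,\cU|_{(-\infty,0]})$ the \emph{past}. It determines $\xi$ and
$\cI|_{(-\infty,0]}$, and it is independent of $\cZ_+$.

\emph{Step 1: $\phi\in H^1$ almost surely.} We have $h'=-g-\bG+g*\bG$. By
Assumption \ref{asm_stat}, the function $k=|h|+|h'|$ satisfies
$\sum_n\sup_{[n,n+1]}k<\infty$ and $\int yk(y)\,dy<\infty$. For $m\ge0$,
Minkowski's inequality gives
\[
  \bigl\||\phi|+|\phi'|\bigr\|_{L^2[m,m+1]}
  \le\sum_{n\ge0}\cU(-n-1,-n]\,\|k\|_{L^2[m+n,m+n+2]}.
\]
Since $\|k\|_{L^2(J)}^2\le\sup_Jk\cdot\int_Jk$, the Cauchy--Schwarz inequality
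shows that the deterministic coefficients add up to at most
$C(\int_m^\infty k)^{1/2}$. Therefore
$\E\|\phi\|_{H^1}^2\le C\,\E[\cU(1)^2]\sum_m\int_m^\infty k<\infty$.

\emph{Step 2: $\xi(0)=\cI(0)>0$ almost surely.} By \eqref{diff},
\[
  \cI(0)-\cI(-t)=-\cZ(-t,0]+\cU(-t,0]+\int_{-t}^0h'\star\cU(s)\,ds,
\]
and $h'\star\cU$ is locally bounded. So on $\{\cI(0)=0\}$, the variables
$X_t=\cZ(-t,0]/\sqrt{2t}$ satisfy $X_t\ge-1$ for all small $t>0$. They are jointly
Gaussian with variance $G_e(t)/t\to1$, and for $s<t$,
\[
  0\le\E[X_sX_t]=\frac{G_e(s)+G_e(t)-G_e(t-s)}{2\sqrt{st}}\le\sqrt{s/t}.
\]
Thus $(X_t,X_{t^2},\dots,X_{t^n})$ converges to a standard normal vector as
$t\downarrow0$. By Fatou's lemma, $\PP\{\cI(0)=0\}\le\Phi(1)^n$ for every $n$,
where $\Phi$ is the normal distribution function.

\emph{Step 3: comparison of two solutions.} Let $\Psi$ be a bounded measurable
function of $\cI$ and the increments of $\cU$ on a bounded interval. By Birkhoff's
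theorem, the forward and backward time averages of $\Psi$ converge almost surely to
the same limit $\bar\Psi$, and $\E\bar\Psi=\E\Psi$. The backward average is a
function of the past. So for almost every fixed past, the forward average along
$\Gamma(\xi-\cZ_+)$ equals the constant $\bar\Psi$ almost surely.

Take a second stationary solution, marked by tildes, and couple the two pasts so
that they have the same $\cZ_-$. Fix a pair of pasts for which the preceding
conclusions hold. Then $\xi(0),\tilde\xi(0)>0$ and $\xi-\tilde\xi\in H^1$. Choose
$a>0$ so that, with positive probability, both $\xi-\cZ_+$ and $\tilde\xi-\cZ_+$
are positive on $[0,a]$. Put $\chi(t)=(1-t/a)^+$ and
$\xi^\circ=\chi\tilde\xi+(1-\chi)\xi$.

The difference $\xi^\circ-\tilde\xi$ lies in $H^1$ and vanishes at $0$. By Lemma
\ref{lem_inverse}(b), it equals $\bG*b$ with $b\in L^2$. Adding $b(s)\,ds\,G(dy)$
to $\mathbb B$ on $\{s>0\}$ adds $\bG*b$ to $\cZ_+$. By the Cameron--Martin
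theorem, $\xi^\circ-\cZ_+$ and $\tilde\xi-\cZ_+$ have equivalent laws. Hence the
forward average along $\Gamma(\xi^\circ-\cZ_+)$ is almost surely the constant that
belongs to the second solution.

On the event chosen above, the inputs $\xi^\circ-\cZ_+$ and $\xi-\cZ_+$ are
positive on $[0,a]$ and equal afterwards. Their images under $\Gamma$ then agree
after time $a$, so the two constants are equal. Taking expectations shows that
$\E\Psi$ is the same for both solutions. This determines the law of $(\cI,\cU)$,
and $\cQ$ is a function of $\cU$.
\end{proof}

\section{State Dynamics}\label{sec_dyn}

\subsection{Martingale Decomposition for Routing and Service}

We reveal the service time of a job when it enters service. The routing rule does
not use service times, so $v_j$ is independent of everything revealed earlier. With
this convention, the profiles $F_\ell(s,\cdot)$ are known at time $s$.

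Suppose a job is delayed at time $s$. Let $\pi(s,t)$ be the conditional probability
that the service in progress at the server it chooses ends after $t$. If $S(s-)<N$,
the choice is uniform among the servers with one job, so
$\pi(s,t)=(F_1-F_2)(s-,t)/(N-S(s-))$. In all cases, therefore,
\begin{equation}\label{routing}
  \bigl|\pi(s,t)-F_1(s,t)/N\bigr|\le S(s-)/N .
\end{equation}

We often consider a sum $X=\sum_j\chi_j$ over service entries or over delayed
arrivals. The term $\chi_j\in[0,a]$ is known once the service time or the chosen
server is revealed. Let $\E_j$ denote conditional expectation just before that
moment, and call $\tilde X=\sum_j\E_j\chi_j$ the \emph{compensator}. For $p\ge2$,
the Burkholder--Rosenthal inequality \cite[Theorem 21.1]{Bur} gives
\begin{equation}\label{BR}
  \Bigl\|\sup_n\Bigl|\sum_{j\le n}(\chi_j-\E_j\chi_j)\Bigr|\Bigr\|_p
  \le C_p\Bigl(\Bigl\|\sum_j\E_j\chi_j^2\Bigr\|_{p/2}^{1/2}+a\Bigr).
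\end{equation}
If the $\chi_j$ are indicators, then
$\E\exp(\theta X-(e^\theta-1)\tilde X)\le1$ for all $\theta\in\R$. The choices
$\theta=\pm1$ give
\begin{equation}\label{count}
  X\le2\tilde X+\cO(1),\qquad \tilde X\le2X+\cO(1).
\end{equation}
These bounds extend to sums over the infinite past by truncation and Fatou's lemma.

\subsection{Equations Governing the Stationary Network}

From here to the end of Section \ref{sec_est}, Assumptions \ref{asm_basic} and
\ref{asm_stat} hold and the network is stationary. We use two elementary facts.

First, an integrable increment of a finite stationary process has mean zero. This
follows by truncating the process and using dominated convergence. The number of
entries at one server in a unit interval is dominated by one plus a renewal count.
Hence $K(0,1]=\cO(N)$, and $K$ has rate $\lambda$ by \eqref{balance}.

Second, if $k$ is integrable and of bounded variation, then the numbers
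$\sup_{[n,n+1]}|k|+\operatorname{Var}_{[n,n+1]}k$ are summable. Let $X$ have
stationary increments and integrable variation on $[0,1]$. Integration by parts on
each unit interval gives
\begin{equation}\label{block}
  \Bigl\|\sup_{0\le t\le1}\ \sup_{s\le t}
  \Bigl|\int_{(-\infty,s]}k(t-u)\,dX(u)\Bigr|\Bigr\|_p
  \le C\,\|\osc_{[0,1]}X\|_p .
\end{equation}
This applies to $k=g$, $k=\bG$ and $k=\bGe$.

Let $\tilde A(t)=A(t)-\lambda t$, and define
\[
  M(t)=\sum_{j:\,\alpha_j\le t}\bigl(\ind{v_j>t-\alpha_j}-\bG(t-\alpha_j)\bigr),
  \qquad Z=\bG\star\tilde A+M,\qquad D=g\star Q .
\]
The number of busy servers is $\bG\star K+M$. Eliminating $K$ by the mass balance
\eqref{balance} gives the renewal equation
\begin{equation}\label{renewal}
  I(t)+Z(t)-\beta\sN=\bG\star Q(t)=\int\bigl(Q(t)-Q(t-y)\bigr)G(dy).
\end{equation}
Apply \eqref{diff} with $k=\bG$ and with $k=\bGe$. For $s\le t$ we obtain
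\begin{align}
  Q(s,t]&=I(t)-I(s)+\int_s^tD(u)\,du+Z(s,t], \label{short}\\
  Q(s,t]&=\int_s^t\bigl(I(u)+Z(u)-\beta\sN\bigr)du+(\bGe\star Q)(s,t].
  \label{long}
\end{align}
Note also that $\int_s^tD(u)\,du=\int Q(s-y,t-y]\,G(dy)$. The following bounds on
the noise are proved in Appendix \ref{app_noise}.

\begin{lemma}\label{lem_noise}
We have $Z(0)=\cO(\sN)$. Moreover, $\osc_{[0,\delta]}Z=\cO(\sqrt{N\delta})$ for
$1/N\le\delta\le1$, and $\int_0^tZ(u)\,du=\cO(\sqrt{Nt})$ for $1\le t\le N$.
\end{lemma}

\section{Steady-State Estimates}\label{sec_est}

\subsection{The Number of Idle Servers}

The first estimate controls the increments of $Q$, although not its size. About
the routing, its proof uses only that $Q$ does not increase while a server is idle.

\begin{proposition}\label{prop_idle}
Each of $\osc_{[0,1]}Q$, $\|I\|_{[0,1]}$, $\|D\|_{[0,1]}$ and
$\|\bGe\star Q\|_{[0,1]}$ is $\cO(\sN)$. For every $t$,
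\begin{equation}\label{profile}
  \sup_{s\le t}\bigl|F_1(s,t)-N\bGe(t-s)\bigr|=\cO(\sN).
\end{equation}
\end{proposition}

\begin{proof}
Fix $p\ge2$. Define
\[
  \rho(t)=\sup_{0\le s\le1}Q(t,t+s],\qquad \zeta=\osc_{[0,1]}Z,\qquad
  \omega(y)=\|\rho(y)-\rho(0)\|_p .
\]
Since $0\le\rho(0)\le A(0,1]$, the number
$\eta=\|\rho(0)\|_p^{1-1/p}\|\zeta\|_p^{1/p}$ is finite.

If $\rho(0)>0$, the supremum is attained at a delayed arrival, where $I=0$. Hence
\eqref{short} gives the maximum principle
\begin{equation}\label{maxpr}
  \rho(0)+I(0)\le\int\rho(-y)\,G(dy)+\zeta\qquad\text{on }\{\rho(0)>0\}.
\end{equation}
For $a,b\ge0$, Taylor's formula gives $b^p-a^p-pa^{p-1}(b-a)\ge|b-a|^p$. By
stationarity, it follows that
$p\,\E[\rho(0)^{p-1}(\rho(0)-\rho(-y))]\ge\omega(y)^p$. Multiply \eqref{maxpr} by
$\rho(0)^{p-1}$, take expectations and apply H\"older's inequality to obtain
\begin{equation}\label{energy}
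  \E\bigl[\rho(0)^{p-1}I(0)\bigr]+\frac1p\int\omega(y)^p\,G(dy)\le\eta^p .
\end{equation}

The function $\omega$ is even and subadditive. Translation is continuous in $L^1$,
so there is $y_0>0$ with $\int g(u)\wedge g(u+y)\,du\ge1/2$ for $0\le y\le y_0$.
Integrating $\omega(y)\le\omega(u)+\omega(u+y)$ against $g(u)\wedge g(u+y)$ shows
that $\omega(y)\le4\int\omega\,dG$ for such $y$. By \eqref{energy} and
subadditivity, $\omega(y)\le C_p(1+y)\eta$ for all $y\ge0$.

Next,
\[
  Q(-y,0]\le\sum_{k=0}^{\lfloor y\rfloor}\rho(k-y)
  \le(1+y)\rho(0)+\sum_{k=0}^{\lfloor y\rfloor}|\rho(k-y)-\rho(0)|.
\]
Insert this in \eqref{renewal}, and use $\E v^2<\infty$ and Lemma \ref{lem_noise}.
We get $I(0)\le2\rho(0)+X$, where $X\ge0$ and $\|X\|_p\le C_p(\sN+\eta)$. Either
$I(0)\le4\rho(0)$ or $I(0)\le2X$, so
$I(0)^p\le4^{p-1}\rho(0)^{p-1}I(0)+2^pX^p$. By \eqref{energy},
\begin{equation}\label{Ieta}
  \|I(0)\|_p\le C_p(\sN+\eta).
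\end{equation}

It remains to bound $\rho$ in terms of $I$. Let $X'=\int_0^1|D(u)|\,du+\zeta$.
Lemma \ref{lem_inverse}(a) and \eqref{renewal} give $D=\sigma*(I+Z-\beta\sN)$
almost everywhere. Hence $\|X'\|_p\le C_p(\sN+\eta)$. Applying \eqref{short} up to
the last delayed arrival in $(s,t]$, if there is one, shows that
\begin{equation}\label{up}
  Q(s,t]\le X',\qquad 0\le s\le t\le1 .
\end{equation}
In particular,
\[
  \|\rho(0)\|_p\le C_p\bigl(\sN+\|\rho(0)\|_p^{1-1/p}N^{1/(2p)}\bigr).
\]
This forces $\|\rho(0)\|_p\le C_p\sN$. So $\eta\le C_p\sN$, and both $I(0)$ and
$X'$ are $\cO(\sN)$.

By \eqref{short}, $Q(0,1]\ge-I(0)-X'$. Together with \eqref{up}, this gives
$\osc_{[0,1]}Q\le I(0)+3X'=\cO(\sN)$. The other three bounds follow from
\eqref{block} and \eqref{renewal}. Finally, $F_1(s,t)$ is a sum of indicators over
entries, with compensator $\int_{(-\infty,s]}\bG(t-u)\,dK(u)$. By \eqref{balance},
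$K(u)-Nu$ has oscillation $\cO(\sN)$ on unit intervals. Hence \eqref{profile}
follows from \eqref{BR} and \eqref{block}.
\end{proof}

\subsection{Comparison of Waiting Jobs and Delayed Arrivals}

For $n\in\mathbb Z$, let $B_n=(-(n+1)/4,-n/4]$. By Proposition \ref{prop_idle},
\begin{equation}\label{UR}
  R(J)=U(J)+\cO(\sN)\qquad\text{for intervals $J$ of length at most one.}
\end{equation}

\begin{lemma}\label{lem_lower}
For $0<\delta\le1/4$,
\[
  \delta\,U(B_0)\le C\min\{S(0),U(0,\delta]\}+\cO(\sN).
\]
\end{lemma}

\begin{proof}
Consider the servers whose service in progress at time $-1/4$ ends in $(0,\delta]$.
This set is known at time $-1/4$. By \eqref{profile}, its size $m$ satisfies
$N\delta\,\bG(1/2)\le m+\cO(\sN)$. Here $\bG(1/2)>0$, because $G$ has mean one. Let
$X$ be the number of these servers that have a waiting job at time $0$. Then
$X\le\min\{S(0),R(0,\delta]\}$.

Suppose that $X\le m/2$. A queue cannot shrink during a service, so at least $m/2$
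of these servers hold exactly one job throughout $B_0$. Count the delayed arrivals
in $B_0$ that join a server of the set holding exactly one job. This count is at
most $X$, and on $\{X\le m/2\}$ its compensator is at least $U(B_0)m/(2N)$. By
\eqref{count},
\[
  (U(B_0)\wedge N)\,m/N\le4X+\cO(1).
\]
The same bound is trivial if $X>m/2$. Since $U(B_0)\le A(B_0)\le N+\cO(\sN)$, the
lemma follows from the lower bound on $m$ and \eqref{UR}.
\end{proof}

A bound in the other direction must allow for jobs that were delayed long ago.

\begin{proposition}\label{prop_collapse}
There are $t_0>0$ and numbers $\theta_n\ge0$ with $\sum_{n\ge0}\theta_n\le1/8$,
not depending on $N$, such that the processes
\[
  \Theta(t)=\sum_{n\ge0}\theta_nS(t-n/4),\qquad V=S-\Theta
\]
satisfy $\delta\,V(0)\le C\,U(t_0,t_0+\delta]+\cO(\sN)$ for $0<\delta\le1/4$.
\end{proposition}

\begin{proof}
For $n\ge0$ let $w_n=(n+1)^{-3/2}+\sum_{m\ge n}\bG(m/4)$. This sequence is
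decreasing, and it is summable because $\E v^2<\infty$. Let $n_1=\lceil\sN\rceil$,
and fix $n_0$ with $\bGe(n_0/4)<1/8$. Since $K(B_m)=N/4+\cO(\sN)$, \eqref{count}
gives
\[
  F_1(-n/4,0)\le2\sum_{m\ge n}\bG(m/4)K(B_m)+\cO(1)
  \le\tfrac12Nw_n+\cO(w_n\sN+1).
\]
For $n\le n_1$ we have $Nw_n\ge cN^{1/4}$. Using \eqref{profile} as well, we see
that outside a negligible event,
\begin{equation}\label{Fbounds}
  F_1(-n/4,0)\le Nw_n,\qquad F_1\bigl(-n/4,(n_0-n)/4\bigr)\le N/4,
  \qquad 0\le n\le n_1 .
\end{equation}
Since $S\le N$, that event contributes $\cO(1)$ to $S(0)$.

For each server counted in $S(0)$, let $s\le0$ be the first time during its current
service at which it had a waiting job. There are four cases.

(i) $s\le-n_1/4$. There are at most $F_1(-n_1/4,0)$ such servers. This is
$\cO(\sN)$ by \eqref{profile}, since $\bGe(y)\le C/y$.

In the other three cases, $s\in B_n$ for some $0\le n<n_1$.

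(ii) The service started at time $s$. It then started with a release. By
\eqref{count}, the number of these servers is at most
$2\sum_{n\ge0}\bG(n/4)R(B_n)+\cO(1)$.

(iii) A job was delayed at time $s$, and $S(s-)\le N/2$. Such an arrival has
$\pi(s,0)\le2F_1(-n/4,0)/N\le2w_n$. By \eqref{count}, the number of these servers
is at most $4\sum_{n\ge0}w_nU(B_n)+\cO(1)$.

(iv) A job was delayed at time $s$, and $S(s-)>N/2$. For a given $n$ there are at
most $F_1(-n/4,0)\le Nw_n$ such servers. If there is one, then by \eqref{Fbounds}
at least $N/4$ of the servers counted in $S(s-)$ complete a service by time
$(n_0-n)/4$. Each completion produces a release. So the contribution of $B_n$ is at
most $4w_n\sum_{i=0}^{n_0}R(B_{n-i})$.

Adding the four bounds and using \eqref{UR}, we obtain
\begin{equation}\label{upper}
  S(0)\le C\sum_{n\ge-n_0}w_{n\vee0}\,U(B_n)+\cO(\sN).
\end{equation}
By stationarity, Lemma \ref{lem_lower} with $\delta=1/4$ gives
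\[
  U(B_n)\le CS(-n/4)+\cO(\sN),\qquad U(B_n)\le CU(B_{n-1})+\cO(\sN).
\]
Apply the first inequality to the terms of \eqref{upper} with $n>L$. Call the
resulting coefficients $\theta_n$, put $\theta_n=0$ for $n\le L$, and fix $L$ so
large that $\sum\theta_n\le1/8$. Iterate the second inequality for the finitely many
remaining terms. This yields $V(0)\le CU(B_{-n_0})+\cO(\sN)$. One more application
of Lemma \ref{lem_lower} completes the proof, with $t_0=n_0/4$.
\end{proof}

\subsection{The Number of Waiting Jobs}

\begin{proposition}\label{prop_queue}
We have $\|S\|_{[0,1]}=\cO(\sN)$ and $U(0,1]=\cO(\sN)$. The event $\{Y(0)>0\}$ is
negligible.
\end{proposition}

\begin{proof}
In Steps 1--3, all processes are divided by $\sN$ and the hats are omitted. Thus
$S\le\sN$ and $\Theta\le\sN/8$. Let $x_0\le x\le\sN/4$, where $x_0$ is a large
constant, and put $T=\sqrt x$ and $\delta=1/\sqrt x$. Call an event \emph{rare} if
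its probability is at most $C_kx^{-k}$ for every $k$, uniformly in $N$ and $x$.
Negligible events are rare. We show that $\{V(0)>x\}$ is rare by using the
stationary process
\[
  \Lambda=(V-x)^++Y=\max\{Q-\Theta-x,\ Y\}.
\]

\emph{Step 1: increments over a window of length $T$.} Let
\[
  \cE(a)=\sup_{a\le s\le t\le a+T}\Bigl|Q(s,t]-\int_s^t(I(u)-\beta)\,du\Bigr| .
\]
The maximum of $m$ variables that are each $\cO(b)$ is $\cO(m^{1/6}b)$. Hence
\eqref{long}, Lemma \ref{lem_noise} and Proposition \ref{prop_idle} give
$\cE(a)=\cO(T^{2/3})$.

Let $a\le s\le t\le a+T$. Let $s'$ be the last time in $(s,t]$ at which $Y$
increases, with $s'=s$ if there is none. Then $S(s')\ge S(s)$ and $Y(t)\le Y(s')$.
Since $I\ge0$,
\begin{equation}\label{drop}
  S(s)-S(t)\le Q(s')-Q(t)\le\beta T+\cE(a).
\end{equation}
Put $\cE'=\cE(0)+\sum_n\theta_n\cE(-n/4)=\cO(T^{2/3})$. Applying \eqref{drop} to
each term of $\Theta$ gives
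\begin{equation}\label{rise}
  (Q-\Theta)(s,T]\le\int_s^T(I(u)-\beta)\,du+\frac{\beta T}8+\cE',
  \qquad 0\le s\le T .
\end{equation}

Let $\Omega_0=\{\beta T+\cE(0)<\sN/2\}$. Its complement is negligible, because
$T\le N^{1/4}$. If $V(s)\le x$, then $S(s)<\sN/2$. On $\Omega_0$, \eqref{drop} then
shows that $S<\sN$ throughout $[0,s]$. Therefore,
\begin{equation}\label{noY}
  \text{on }\Omega_0,\qquad 0\le s\le T\text{ and }V(s)\le x
  \quad\text{imply}\quad Y(s)\le Y(0).
\end{equation}

\emph{Step 2: a good event.} Let
$\epsilon(t)=\osc_{[t-2\delta,t]}Z+\int_{t-2\delta}^t|D(u)|\,du$. This is
$\cO(x^{-1/4})$. Let $\Omega_x$ be the part of $\Omega_0$ on which
\[
  \cE'\le\frac{\beta T}8,\qquad \int_0^{t_0+1}I(t)\,dt\le\frac{\beta T}8,\qquad
  \int_0^T\epsilon(t)\,dt\le\frac{\beta T}8,\qquad \int_0^TI(t)\,dt\le\frac x8,
\]
and on which, for all integers $0\le k\le T/\delta$,
\[
  V(k\delta)\ge x/2\quad\text{implies}\quad
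  U\bigl(t_0+k\delta,\,t_0+(k+1)\delta\bigr]>0 .
\]
By Markov's inequality, each of the first four conditions fails only on a rare
event. The last condition fails for a given $k$ only if the error term in
Proposition \ref{prop_collapse}, which is now $\cO(1)$, is at least $\sqrt x/2$.
There are at most $x+1$ values of $k$. Hence $\Omega_x^c$ is rare.

\emph{Step 3: the drift.} We claim that on $\Omega_x$,
\begin{equation}\label{drift}
  \Lambda(T)-\Lambda(0)\le-\frac{\beta T}2\,\ind{V(T)>x}.
\end{equation}
If $V(T)\le x$, then $\Lambda(T)=Y(T)\le Y(0)\le\Lambda(0)$ by \eqref{noY}. So
assume $V(T)>x$, in which case $\Lambda(T)=Q(T)-\Theta(T)-x$.

Suppose first that $V\ge x/2$ on $[0,T]$. For $t\in[t_0+1,T]$, there is then a
delayed arrival in $(t-2\delta,t]$. If $s$ is the last one, then $I(s)=0$ and
$Q(t)\le Q(s)$, so $I(t)\le\epsilon(t)$ by \eqref{short}. Thus
$\int_0^TI(t)\,dt\le\beta T/4$. By \eqref{rise},
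$\Lambda(T)-\Lambda(0)\le(Q-\Theta)(0,T]\le-\beta T/2$.

Suppose next that $V(s)<x/2$ for some $s\in[0,T]$. By \eqref{rise} and \eqref{noY},
\[
  \Lambda(T)=(Q-\Theta)(s,T]+V(s)+Y(s)-x
  \le\frac x8+\frac{\beta T}4+\frac x2+Y(0)-x .
\]
This is at most $\Lambda(0)-\beta T/2$ if $x_0\ge4\beta^2$, which proves
\eqref{drift}.

The case distinction on $V(T)$ also shows that, on the whole sample space,
\[
  (\Lambda(T)-\Lambda(0))^+\le\bigl((Q-\Theta)(0,T]\bigr)^+
  +\mathbf 1_{\Omega_0^c}A(0,T]=\cO(T).
\]
The increment $\Lambda(T)-\Lambda(0)$ is integrable, so its mean is zero. By
\eqref{drift} and the Cauchy--Schwarz inequality,
\[
  \frac{\beta T}2\,\PP\bigl(\{V(T)>x\}\cap\Omega_x\bigr)
  \le CT\,\PP(\Omega_x^c)^{1/2}.
\]
Hence $\{V(0)>x\}$ is rare. Since $V\le\sN$, it follows that $V(0)^+=\cO(1)$.
Finally, $\|S(0)\|_p\le\|V(0)^+\|_p+\frac18\|S(0)\|_p$, so $S(0)=\cO(1)$.

\emph{Step 4: conclusion.} We return to unscaled processes. We have shown that
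$S(0)=\cO(\sN)$. Lemma \ref{lem_lower} gives $U(0,1]=\cO(\sN)$, and
$\|S\|_{[0,1]}\le S(0)+U(0,1]$. In particular, $\{S(0)=N\}$ is negligible.

Call a service \emph{crowded} if its queue holds at least three jobs at some time
during the service. Each crowded service ends with a unit decrease of $Y$. Since
arrivals are Poisson, $Y$ increases, and hence also decreases, at rate
$\lambda\PP\{S(0)=N\}$. By Campbell's formula, the expected number of crowded
services in progress at time $0$ equals the expected total length of those that
start in $(0,1]$. The Cauchy--Schwarz inequality now gives
\[
  \PP\{Y(0)>0\}\le\bigl(\lambda\PP\{S(0)=N\}\bigr)^{1/2}(\lambda\E v^2)^{1/2},
\]
which completes the proof.
\end{proof}

\section{Proof of Convergence Results}\label{sec_conv}

\subsection{Convergence on Finite Intervals}

We write $o_P(1)$ for a term that tends to zero in probability, uniformly on the
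time interval under consideration.

\begin{proof}[Proof of Theorem \ref{thm_transient}]
Fix $T,b>0$, and let $\tau=T\wedge\inf\{t:\hat U(t)\ge b\}$. On $[0,\tau]$, both $Q$
and $R$ are at most $Q(0)+b\sN+1$. In particular, with probability tending to one,
$Y=0$ on $[0,\tau]$.

\emph{The first level.} A job that is not delayed occupies a server exactly as it
would in the infinite-server queue. Therefore
\begin{multline*}
  N-I(t)=F_1(0,t)+\lambda G_e(t)+Z_+(t)\\
  -\sum_{j\text{ delayed in }(0,t]}\ind{v_j>t-\gamma_j}
  +\sum_{j\text{ released in }(0,t]}\ind{v_j>t-\alpha_j}.
\end{multline*}
The service times of the delayed jobs, in order of arrival, are i.i.d.\ with
distribution $G$. So are those of the released jobs, in order of release. Lemma
\ref{lem_gc} applies to each of the two sums, and gives
\begin{equation}\label{T1}
  \hat I=-\xi_1^N+\beta G_e-\hat Z_++\bG\star\hat Q+o_P(1)
  \qquad\text{on }[0,\tau].
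\end{equation}

\emph{The second level.} For $s\le\tau$ and $s\le t\le T$, the number $F_1(s,t)$
differs by at most $Q(0)+U(\tau)$ from
$F_1(0,t)+\#\{j:0<\gamma_j\le s,\ v_j>t-\gamma_j\}$. By Lemma \ref{lem_gc} and the
law of large numbers for $A$, uniformly in such $s$ and $t$,
\[
  F_1(s,t)/N=\bGe(t)+\int_0^s\bG(t-u)\,du+o_P(1)=\bGe(t-s)+o_P(1).
\]
Let $X(t)$ count the jobs delayed in $(0,t\wedge\tau]$ that choose a server whose
current service ends by time $t$. For fixed $t$, the difference between $X(t)$ and
its compensator has variance at most $b\sN+1$. By \eqref{routing},
\[
  \hat X(t)-\int_{(0,t\wedge\tau]}G_e(t-s)\,d\hat U(s)\to0
  \qquad\text{in probability}.
\]
The first term is nondecreasing in $t$, and the second is $(b+1)$-Lipschitz. So the
convergence is uniform on $[0,T]$. On $[0,\tau]$ we have $Q=F_2(0,\cdot)+U-X$ as
long as $Y=0$. Hence
\begin{equation}\label{T2}
  \hat Q=\xi_2^N+\bGe\star\hat U+o_P(1)\qquad\text{on }[0,\tau].
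\end{equation}

\emph{Conclusion.} The map $q\mapsto\bG\star q$ is $2$-Lipschitz in the uniform
norm. Let $f^N=-\xi_1^N+\beta G_e-\hat Z_++\bG\star\xi_2^N$. This process does not
depend on $b$, and it converges weakly to the input in \eqref{reduce} with
$z=\cZ_+$. By \eqref{T1}, \eqref{T2}, \eqref{hker} and \eqref{balance},
\[
  (\hat I,\hat U)=\Gamma(f^N+o_P(1))\qquad\text{on }[0,\tau].
\]
Lemma \ref{lem_map} gives $\hat U(\tau)\le C_T\|f^N\|_{[0,T]}+o_P(1)$. Hence
$\limsup_N\PP\{\tau<T\}\to0$ as $b\to\infty$. The theorem now follows from the
continuity of $\Gamma$ and from \eqref{T2}.
\end{proof}

\subsection{Relative Compactness in Steady State}

For the rest of this section, the network is stationary and Assumptions
\ref{asm_basic} and \ref{asm_stat} hold.

\begin{lemma}\label{lem_Qid}
For every $t$, $\hat Q(t)-\bGe\star\hat U(t)\to0$ in probability.
\end{lemma}

\begin{proof}
Take $t=0$. Since $\E v^2<\infty$, we have $y\bGe(y)\to0$. So we can choose
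$L=L_N\to\infty$ with $L/\sN\to0$ and $\sN\,\bGe(L)\to0$. By Proposition
\ref{prop_queue}, $Y=0$ on $[-L,0]$ outside a negligible event. In that case
$Q(0)=F_2(-L,0)+X$, where $X$ counts the jobs delayed in $(-L,0]$ that choose a
server whose current service ends after $0$. We have
\[
  \E F_2(-L,0)\le\E F_1(-L,0)=\lambda\bGe(L)=o(\sN).
\]
The compensator of $X$ is $\tilde X=\int_{(-L,0]}\pi(s,0)\,dU(s)$. Applying
\eqref{routing}, \eqref{profile} and Proposition \ref{prop_queue} on each unit
interval, we obtain
\[
  \E\bigl|\tilde X-\bGe\star U(0)\bigr|
  \le CL+C\sN\int_L^\infty\bGe(y)\,dy=o(\sN).
\]
Finally, $\E(X-\tilde X)^2\le\E\tilde X\le C\sN$.
\end{proof}

\begin{proposition}\label{prop_tight}
The sequence $(\hat I,\hat Q,\hat U,\hat Z)$ is $C$-tight, and the first and third
components of every limit satisfy \eqref{refl}.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_noise}, $\E(\osc_{[0,\delta]}\hat Z)^4\le C\delta^2$ for
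$1/N\le\delta\le1$. Hence $\hat Z$ is $C$-tight. Lemma \ref{lem_Qid}, \eqref{diff}
and \eqref{balance} give $\hat R(s,t]-\int_s^t\bG\star\hat U(u)\,du\to0$ in
probability. By \eqref{block}, the supremum of the integrand over a unit interval is
$\cO(1)$. Since $\hat R$ is monotone, it is $C$-tight. By \eqref{short}, for any
fixed $s$ and all $t\ge s$,
\[
  \hat I(t)=\Bigl(\hat I(s)-\hat R(s,t]-\int_s^t\hat D(u)\,du-\hat Z(s,t]\Bigr)
  +\hat U(s,t].
\]
By Proposition \ref{prop_idle}, the process in parentheses is $C$-tight. By
\eqref{balance}, $(\hat I,\hat U-\hat U(s))$ is its image under the ordinary
Skorokhod map, which is continuous. This proves the claims for $(\hat I,\hat U)$.
Finally, $\hat Q(0)$ is tight by Proposition \ref{prop_queue}, and $dQ=dU-dR$.
\end{proof}

\subsection{Characterization of Subsequential Limits}

\begin{proof}[Proof of Theorem \ref{thm_stationary}]
We first identify the noise. The points $(\gamma_j,v_j)$ form a Poisson process
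with intensity $\lambda\,ds\,G(dy)$. Let $Z_-(t)$ be the centered number of points
with $\gamma_j\le0$ and $\gamma_j\le t<\gamma_j+v_j$, and put $Z_+(t)=0$ for $t<0$.
The finite-dimensional distributions of $(\hat Z_-,\hat Z_+)$ converge to those of
\eqref{noise}, and $Z_+$ is independent of $(Z_-,U|_{(-\infty,0]})$.

The sum $Z_-+Z_+$ is obtained from $Z$ by replacing $\alpha_j$ with $\gamma_j$ in
the definition of $M$. Only delayed jobs are affected. Their terms are martingale
differences when taken in order of release. Therefore
\[
  \E\bigl(Z(t)-Z_-(t)-Z_+(t)\bigr)^2\le2\,\E\bigl[\bG\star(U+R)(t)\bigr]\le C\sN .
\]

Now take a subsequential limit $(\cI,\cQ,\cU,\cZ,\cZ_+)$ of
$(\hat I,\hat Q,\hat U,\hat Z,\hat Z_+)$, and set $\cZ_-=\cZ-\cZ_+$. By the above,
$(\cZ_-,\cZ_+)$ has the law and the independence property required in Definition
\ref{def_stat}. Shift invariance passes to the limit, and
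$\E[\cU(1)^2]<\infty$ by Proposition \ref{prop_queue}.

It remains to verify \eqref{limstat}. The part of $\bGe\star\hat U(t)$ that comes
from times before $t-L$ has mean at most $C\int_L^\infty\bGe$. The part $y>L$ of the
scaled integral in \eqref{renewal} has $L^1$ norm at most
$C\int_L^\infty(1+y)\,G(dy)$. Both bounds also hold for the limit, and they vanish
as $L\to\infty$. The remaining parts are continuous functionals of the paths. Hence
Lemma \ref{lem_Qid} and \eqref{renewal} give \eqref{limstat} for each $t$, and then
for all $t$ by continuity.

Thus every subsequential limit is a stationary solution. By Theorem
\ref{thm_unique}, the whole sequence converges. The other assertions follow from
Propositions \ref{prop_idle} and \ref{prop_queue}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_delay}]
By uniform integrability, $\E\hat U(1)\to\kappa<\infty$. If $\kappa=0$, then
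$\cI=\beta-\cZ$, which contradicts $\cI\ge0$.

The quantity $\lambda\PP\{W>y\}$ is the expected number of arrivals in $(0,1]$ that
wait longer than $y$. Those that find $S=N$ contribute $o(1)$. Every other delayed
job waits until the end of the current service at its server. Hence
\[
  \lambda\PP\{W>y\}=\E\int_{(0,1]}\pi(s,s+y)\,dU(s)+o(1).
\]
For $y=0$ the integrand is one. For $y>0$ it converges in probability to $\bGe(y)$,
uniformly in $s$. This follows from \eqref{routing}, \eqref{profile} and the
monotonicity of $F_1$ in its second argument. Since $\hat U(1)$ is bounded in $L^2$,
the first limit follows.

By Little's law, $\lambda\E W=\E S(0)+\E Y(0)$. Theorem \ref{thm_stationary} gives
$\E\hat S(0)\to\E\cQ(0)=\kappa\int_0^\infty\bGe=\kappa\,\E v^2/2$. Under the
additional moment condition, $\E Y(0)\to0$ by Lemma \ref{lem_Y}.
\end{proof}

\appendix

\section{Bounds on the Noise}\label{app_noise}

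\begin{proof}[Proof of Lemma \ref{lem_noise}]
For the centered Poisson process,
$\osc_{[0,\delta]}\tilde A=\cO(\sqrt{N\delta})$ when $\delta\ge1/N$. By
\eqref{diff} and \eqref{block}, $\bG\star\tilde A$ satisfies the first two bounds.
Its integral over $[0,t]$ has the form $\int\varphi\,d\tilde A$, with $\varphi$
deterministic, $0\le\varphi\le1$ and $\int\varphi=t$. This is $\cO(\sqrt{Nt})$.

We turn to $M$. By \eqref{block}, $\bG\star K(0)$ and $\|g\star K\|_{[0,1]}$ are
$\cO(N)$. So $M(0)=\cO(\sN)$ by \eqref{BR}. For $0\le s\le t\le1$, the variable
$-M(s,t]$ is the number of departures in $(s,t]$ minus its compensator
$\int_s^tg\star K(u)\,du$. Hence
\[
  M(s,t]=\cO\bigl(\sqrt{N(t-s)}+1\bigr),\qquad
  \osc_{[s,t]}M\le|M(s,t]|+2\int_s^tg\star K(u)\,du .
\]
Choose $m$ with $2^m\le N\delta<2^{m+1}$. On each interval of length
$\delta2^{-m}$, the oscillation of $M$ is $\cO(1)$. For $p>2$, dyadic chaining gives
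\[
  \|\osc_{[0,\delta]}M\|_p
  \le C_p\sum_{k=0}^m2^{k/p}\sqrt{N\delta2^{-k}}+C_p2^{m/p}\le C_p\sqrt{N\delta}.
\]

Finally, let $\psi(s,y)\le y\wedge t$ be the length of $[s,s+y)\cap[0,t]$. Then
$\int_0^tM(u)\,du$ is the compensated sum of the terms $\psi(\alpha_j,v_j)$. An
interval of length $y$ meets at most $y+2$ of the intervals $(n,n+1]$, so
$\sum_n\sup_{s\in(n,n+1]}\psi(s,y)\le t(y+2)$. The conditional second moments
therefore add up to at most
\[
  \sum_nK(n,n+1]\ \E\Bigl[v\sup_{s\in(n,n+1]}\psi(s,v)\Bigr]=\cO(Nt).
\]
By \eqref{BR}, the integral is $\cO(\sqrt{Nt}+t)=\cO(\sqrt{Nt})$.
\end{proof}

\section{A Uniform Law of Large Numbers}

\begin{lemma}\label{lem_gc}
Let $v_1,v_2,\dots$ be i.i.d.\ with an arbitrary distribution $G$. Then
\[
  \frac1n\ \sup_{m\le n}\ \sup_{y_1\ge\dots\ge y_m}
  \Bigl|\sum_{j=1}^m\bigl(\ind{v_j>y_j}-\bG(y_j)\bigr)\Bigr|\to0
  \qquad\text{in probability}.
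\]
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$, and split the indices into consecutive blocks of length
$b=\lceil\varepsilon n\rceil$. Consider a complete block, and let $y'$ and $y''$ be
its first and last thresholds. Each $y_j$ in the block lies between them. By the
Glivenko--Cantelli theorem, the block contributes at most
$b(\bG(y'')-\bG(y'))+n\,o_P(1)$ in absolute value, uniformly in the thresholds. By
monotonicity, the first terms add up to at most $b$. There are at most
$1/\varepsilon$ complete blocks, and an incomplete block contributes at most $b$.
Let $n\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\section{Jobs Beyond the Second Position}

\begin{lemma}\label{lem_Y}
Suppose Assumptions \ref{asm_basic} and \ref{asm_stat} hold, and
$\E v^{2+\varepsilon}<\infty$ for some $\varepsilon>0$. Then $\E Y(0)\to0$ in steady
state.
\end{lemma}

\begin{proof}
Let $r(t)$ be the largest residual service time at time $t$. We first check that
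$\E Q(0)<\infty$ for fixed $N$. Let $x_i$ be the residual service time at server $i$
plus the number of jobs waiting there. Between events, $\sum_ix_i^2$ decreases at
rate $2\sum_ix_i\ge2Q$. An arrival increases it in conditional mean by at most
$2(r+Q/N)+\E v^2$. A release increases it in conditional mean by
$\operatorname{Var}v$. For the network started empty, we therefore have
\[
  2\Bigl(1-\frac\lambda N\Bigr)\E\int_0^tQ(u)\,du
  \le2\lambda\,\E\int_0^tr(u)\,du+2\lambda t\,\E v^2
  \le(\lambda^2+2\lambda)\,t\,\E v^2 .
\]
The ergodic theorem and Fatou's lemma show that the stationary mean of $Q$ is
finite.

Now consider the stationary network. A job that joins a queue of $m\ge2$ jobs is
counted in $Y$ for one residual service time and $m-2$ full service times. This
happens only if $S=N$, and then $m-2\le Y/N$. By Little's law and the Poisson
arrivals,
\[
  \E Y(0)\le\lambda\,\E\bigl[r(0)\ind{S(0)=N}\bigr]+\frac\lambda N\,\E Y(0).
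\]
By Campbell's formula, $\E[r(0)\ind{r(0)>y}]\le\lambda\,\E[v^2\ind{v>y}]$. Hence,
for every $y>0$,
\[
  \frac\beta{\sN}\,\E Y(0)
  \le\lambda y\,\PP\{S(0)=N\}+\lambda^2y^{-\varepsilon}\,\E v^{2+\varepsilon}.
\]
Take $y=N^{3/\varepsilon}$, and recall that $\{S(0)=N\}$ is negligible.
\end{proof}

\end{document}
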